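# Height-free isogeny estimates and large Galois orbits on Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ and $y$ be non-CM points in one Hecke orbit on a compact Shimura curve over an arbitrary totally real field. We prove that $y$ is joined to a Galois conjugate of $x$ by a Hecke correspondence whose degree is polynomially bounded in the degrees of the two points. The bound involves no height. Consequently, the number of points of degree at most $d$ in a non-CM Hecke orbit is polynomially bounded in $d$, uniformly in the orbit. We also obtain large Galois orbits for the points of a curve which satisfy a single Hecke relation, provided that the curve lacks a certain symmetry.

## 1. Introduction

The isogeny theorem of Masser and Wüstholz [MW93] bounds the least degree of an isogeny between two abelian varieties in terms of their height and the degree of their field of definition. To extract large Galois orbits from it, one must first bound the height. Daw and Orr [DO] did so for quaternionic points on certain degenerating curves in $\mathcal A_2$, and conjectured large Galois orbits on all Hodge generic curves. Their height bound, like its successors, depends on an auxiliary curve through the point.

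One expects that neither the auxiliary curve nor the height is needed. The goal of this paper is to prove this, up to Galois conjugation, for the Hecke correspondences on every compact Shimura curve.

Let $F$ be a totally real field. Let $B$ be a division quaternion algebra over $F$, split at exactly one real place, with discriminant $\mathfrak D$. Let $X(1)$ be the Shimura curve over $F$ attached to $B^\times/F^\times$ at maximal level. Two non-CM points $x,y$ in one Hecke orbit lie on the Hecke correspondence of exactly one level $\mathfrak n(x,y)$, an ideal prime to $\mathfrak D$. We write $\delta(x,y)$ for its norm. See section 3 for the definitions.

**Theorem 1.1.** *There is a constant $\kappa$, depending only on $B$, with the following property. Let $x,y\in X(1)(\overline F)$ be non-CM points in one Hecke orbit, and let $d=[F(x,y):F]$. Then there exists $\sigma\in\mathrm{Gal}(\overline F/F)$, preserving this orbit, such that*
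$$\delta(\sigma x,y)\le(2d)^\kappa\qquad\text{and}\qquad\delta(\sigma y,x)\le(2d)^\kappa .$$

**Corollary 1.2.** *There is a constant $\kappa'$, depending only on $B$, such that:*

1. *every non-CM Hecke orbit contains at most $(2d)^{\kappa'}$ points of degree at most $d$ over $F$;*
2. *in Theorem 1.1, $\mathfrak n(x,y)$ is the product of an ideal of norm at most $(2d)^{\kappa'}$ and at most $\kappa'\log(2d)$ distinct primes.*

Call an irreducible curve $C\subset X(1)^2$ over $\overline F$ *reversible* if the transpose of some Galois conjugate of $C$ is a component of a Hecke translate of $C$. For all other curves we obtain large Galois orbits from a single relation, so the intersections need not be unlikely.

**Theorem 1.3.** *Suppose that $C$ is not reversible. There is a constant $\kappa_C$ such that every $(x,y)\in C(\overline F)$ whose coordinates are non-CM and lie in one Hecke orbit satisfies*
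$$\delta(x,y)\le(2[F(x,y):F])^{\kappa_C}.$$

We expect that Theorem 1.1 holds with $\sigma=1$, but we cannot prove this. It would be a polynomial analogue of Elkies' conjecture on $\mathbb Q$-curves [Elk04], and our method gives no information about the Atkin–Lehner quotients involved. We do not treat the non-compact modular curves, and we do not compute the exponents.

### 1.1. Outline of the paper

Section 2 describes earlier work and section 3 fixes notation. The pair $(x,y)$ gives a point $P$ on a Shimura curve $Y$ of large level. In section 4, we show that the Néron–Tate pairing of two distinct points of $Y$ is never much larger than zero. In section 5, we show that it is never much smaller than zero. In section 6, we equate a short sum and a long sum of Hecke operators on the Mordell–Weil group, both with positive coefficients.

In section 7, we apply this identity to the trace of $P$. The short sum detects the height of $P$. The long sum is small unless the conjugation in Theorem 1.1 exists. The resulting height bound is then compared with the isogeny theorem.

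## 2. Background

Mazur [Maz78] bounded prime isogeny degrees of elliptic curves over $\mathbb Q$, and Merel [Mer96] bounded torsion over fields of bounded degree. Both used quotients of rank zero of modular Jacobians. Uniform boundedness of non-CM isogenies in bounded degree is conjectural (see [Bou26, Hypothesis 3]). For Shimura curves over $\mathbb Q$, Arai and Momose [AM14] have results over fixed number fields. The theorem of Cadoret and Tamagawa [CT13] allows all fields of bounded degree, but concerns one prime at a time and gives no rate.

The Zilber–Pink conjecture has been proved for curves in $\mathcal A_2$ [OAI26a] and in $Y(1)^3$ [Pap26]. A preprint on the conjecture for mixed Shimura varieties [OAI26b] is cited in [ADEF]; we have not seen it and do not use it. That conjecture concerns atypical points on a fixed subvariety, whereas Theorem 1.1 concerns all non-CM points.

Comparing a height bound on a curve of large level with the isogeny theorem is the strategy of Bilu and Parent [BP11]. The closest precedent for our height bound is due to Parent [Par18], who combined the winding quotient with Mumford's repulsion principle to study quadratic points on $X_0(p)$. Section 4 is a version of Mumford's inequality [Mum65] which is uniform in the level. The descent by auxiliary polynomials in section 5 follows the interpolation argument of [OAI26a, §2], itself in the tradition of Bombieri and André. There the centre of the expansions is fixed, while here it moves. The central points of section 7 come from [Elk04].

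## 3. Preliminaries

### 3.1. Notation

Implied constants and the constants $c_i>0$ depend only on $B$ and on choices which are made once. In particular, they never depend on the level $\mathfrak n$. A sum $\sum_w$ runs over the places of a sufficiently large number field $k$, with weights $[k_w:\mathbb Q_w]/[k:\mathbb Q]$. A term $O_w(1)$ is bounded by a constant which depends only on the place of $\mathbb Q$ below $w$ and is zero for almost all places.

### 3.2. Hecke orbits

Let $G=B^\times/F^\times$ and fix a maximal order $\mathcal O\subset B$. Put
$$\mathcal K=\prod_{\mathfrak p\mid\mathfrak D}G(F_\mathfrak p)\times\prod_{\mathfrak p\nmid\mathfrak D}\mathrm{PGL}_2(\mathcal O_{F,\mathfrak p}),\qquad X(1)(\mathbb C)=G(F)\backslash\mathcal H^\pm\times G(\hat F)/\mathcal K .$$
A point $[z,g]$ is non-CM if $z$ has trivial stabiliser in $G(F)$. Its Hecke orbit is then identified with $G(\hat F)/\mathcal K$. This is the restricted product of the vertex sets of the Bruhat–Tits trees $\mathcal T_\mathfrak p$ for $\mathfrak p\nmid\mathfrak D$, and
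$$\mathfrak n(x,y)=\prod_\mathfrak p\mathfrak p^{\mathrm{dist}(x_\mathfrak p,y_\mathfrak p)}.$$
Hecke correspondences are defined over $F$. Hence the stabiliser of the orbit in $\mathrm{Gal}(\overline F/F)$ acts by isometries on each tree.

### 3.3. The curves $X$ and $Y$

For a compact open subgroup $U\subset\hat B^\times$, let $M_U$ be the Shimura curve of level $U$ for $B^\times$. Fix a product $a=\ell_1\ell_2$ of two distinct odd rational primes, prime to $\mathfrak D$.

Let $\mathfrak n$ be an ideal prime to $a\mathfrak D$, of norm $N\ge3$. Let $R\subset\hat{\mathcal O}$ be the standard Eichler order of level $\mathfrak n$, and let $U_\mathfrak n=\{u\in R^\times:u\equiv1\bmod a\}$. Put
$$Y=M_{U_\mathfrak n}/\hat F^\times,\qquad X=M_{U_1}/\hat F^\times .$$
There are no elliptic points at these levels, so all geometric components have genus at least $2$.

The dual of $R$ for $\mathrm{Tr}_{F/\mathbb Q}\circ\mathrm{Trd}$ is $\eta^{-1}R$, where $\eta\in\hat B^\times$ normalises $R$ and is central at the primes dividing $a$. We have
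$$N':=|\mathrm{Nrd}\,\eta|^{-1}=N\cdot\mathrm{Nm}(\mathfrak D)\cdot\mathrm{disc}(F)^2 .$$
Right translation by $\eta$ is the Atkin–Lehner involution $W$ of $Y$.

Let $\pi_1\colon Y\to X$ be the projection, and let $\pi_2=\pi_1W$. Both maps are bijective on geometric components and étale of degree
$$D=N\prod_{\mathfrak p\mid\mathfrak n}(1+\mathrm{Nm}(\mathfrak p)^{-1}),\qquad N\le D\le N^2 .$$
The map $Y\to X(1)^2$ induced by $(\pi_1,\pi_2)$ has image the Hecke correspondence of level $\mathfrak n$. Its fibres over non-CM points have $O(1)$ elements.

Fix a Weil height $h\ge1$ on $X(1)$, attached to an ample divisor and invariant under $\mathrm{Gal}(\overline F/F)$. For $P\in Y(\overline F)$, we write $h(P)$ for the height of the image of $\pi_1P$.

### 3.4. The isogeny theorem

**Lemma 3.1.** *Let $(x,y)$ lie on a Hecke correspondence of $X(1)$ whose level has norm $N$. Then:*

1. $h(y)\ll h(x)+\log N$;
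2. *if $x$ is non-CM, then $N\le(2[F(x,y):F]\,h(x))^{c_1}$.*

*Proof.* Choose a CM extension $E/F$. The space $B\otimes_FE$ carries a polarisable variation of Hodge structures of type $\{(-1,0),(0,-1)\}$ over $\mathcal H$, equivariant for left multiplication by $B^\times_+$ [Car86, §2]. The lattice $\Lambda=\mathcal O\otimes_{\mathcal O_F}\mathcal O_E$ defines abelian varieties $A_z$. They form an abelian scheme over a fixed projective curve over $\overline{\mathbb Q}$ which covers every component of $X(1)$. Its Hodge bundle has positive degree, so $\max(1,h_{\rm Falt}(A_z))$ is comparable with $h$.

Lift $x$ to $z\in\mathcal H$ and $y$ to $\gamma z$, with $\gamma\in B_+^\times$. The distance by which $\gamma$ moves the origin of $\mathcal T_\mathfrak p$ differs from the exponent of $\mathfrak p$ in the level by $O(1)$, and by zero outside a fixed finite set. After scaling by $F^\times$, we may assume that $\gamma\in\mathcal O$ and $\mathrm{Nm}(\mathrm{Nrd}\,\gamma)\ll N$. Then $\gamma$ is an isogeny $A_z\to A_{\gamma z}$ of degree $O(N^4)$. An isogeny changes the Faltings height by at most half the logarithm of its degree. This proves (1).

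By [MW93, GR14], there is an isogeny $\beta\colon A_z\to A_{\gamma z}$ of degree at most $(2[F(x,y):F]h(x))^{O(1)}$. If $x$ is non-CM, the Mumford–Tate group of $A_z$ contains the norm one group of $B$. Hence $\gamma^{-1}\beta$ commutes with $B$.

For $\mathfrak p\nmid\mathfrak D$, write $\Lambda_\mathfrak p=\mathcal O_{F,\mathfrak p}^2\otimes\Lambda'$. Then $\beta=\gamma_0\otimes\epsilon$, where $\gamma_0$ is a primitive integral multiple of $\gamma$. Since $\beta$ is integral, so is $\epsilon$. Therefore $\beta\Lambda_\mathfrak p\subset\gamma_0\Lambda_\mathfrak p$. Taking the product over $\mathfrak p$ gives $\deg\beta\gg N$, which proves (2). ∎

## 4. An upper bound for the Néron–Tate pairing

On each geometric component of $X$ or $Y$, let $\xi$ be the canonical class divided by its degree. Let $J=\mathrm{Pic}^0(Y)$ and put $[P]=P-\xi\in J(\overline F)\otimes\mathbb Q$. We write $\langle P,Q\rangle$ for the Néron–Tate pairing of $[P]$ and $[Q]$, normalised as minus the arithmetic intersection number. It is zero if $P$ and $Q$ lie on different components. In this section and the next, we work on one component.

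### 4.1. Green functions

We recall the local structure of a geometric component $\tilde Y$ of $M_U$, where $U\subset U_\mathfrak n$ is a principal congruence subgroup of level prime to $\mathfrak D$. At every archimedean place, $\tilde Y$ is a congruence quotient of $\mathcal H$ for a quaternion algebra over $F$ [YZZ13, §3.1]. Let $w$ be a finite place above $\mathfrak p$, and let $q=\mathrm{Nm}(\mathfrak p)$. The following facts are in [Car86, §§6, 7, 9], [BZ95] and [YZ18, §4].

* **(a)** If $\mathfrak p\mid\mathfrak D$, then $\tilde Y$ is a Mumford curve. Its dual graph is a congruence quotient of the $(q+1)$-regular tree, for a totally definite quaternion algebra.
* **(b)** If $\mathfrak p\nmid\mathfrak D$ and $U_\mathfrak p$ is maximal, then $\tilde Y$ has good reduction. Changes of level away from $\mathfrak p$ are étale on the smooth models.
* **(c)** Suppose that $U_\mathfrak p$ has level $\mathfrak p^k$ with $k\ge1$, and that $U$ is sufficiently small away from $\mathfrak p$. Then $\tilde Y$ has a regular model over a discrete valuation ring of ramification index $e=q^{k-1}(q-1)$ over $\mathcal O_{F,\mathfrak p}$. The special fibre is reduced and has $\nu=q^{k-1}(q+1)$ components, permuted transitively by $\mathrm{SL}_2(\mathcal O_{F,\mathfrak p})$. The components meet exactly at the supersingular points, and each contains all of them.

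For archimedean $w$, let $\mu_w$ be the hyperbolic probability measure. For finite $w$, let $\mu_w$ be the uniform probability measure on the Berkovich points attached to the components of the special fibre. We push these measures forward to $Y$ and $X$. They are compatible with pull-back, up to the degree.

Let $g_w(P,Q)$ be the Green function of $\mu_w$ [Zha93]. It is symmetric, behaves like $-\log|t|_w$ at its pole, and has $\mu_w$-mean zero. The function $g_w(P,\cdot)$ is subharmonic away from $P$ and superharmonic away from the support of $\mu_w$. For a covering $f$ between two of our curves,
$$g_w(f(P),Q)=\sum_{f(Q')=Q}g_w(P,Q').\tag{4.1}$$

**Lemma 4.1.** *On $Y$ we have $g_w\ge-b_w/D$, where $b_w\ge0$ and $\sum_wb_w\ll\log N$.*

*Proof.* Suppose that $w$ is archimedean. Let $\mathcal V\asymp D$ be the area and let $k_s$ be the heat kernel. Then
$$g_w=2\pi\int_0^\infty(k_s-1/\mathcal V)\,ds .$$
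The first eigenvalue is at least $3/16$, by [JL70, GJ78]. Also $k_1$ is bounded, because $Y$ covers $X$. Hence $|k_s-1/\mathcal V|\ll\exp(-3s/16)$ for $s\ge1$. Use $k_s\ge0$ for $s\le6\log D$, and this estimate for larger $s$. We get $g_w\ge-O(\log N)/D$.

Suppose that $w$ is finite. By (4.1), it is enough to prove that $g_w\ge-b_w/\tilde D$ on some cover $\tilde Y$, where $\tilde D$ is the degree of $\tilde Y\to X$. By the minimum principle, applied in each variable in turn, it is enough to do so on the support of $\mu_w$. If $w\nmid a\mathfrak D\mathfrak n$, then (b) allows $b_w=0$.

If $w\mid\mathfrak D$, take $U$ of level $a\mathfrak n$. The dual graph has $\asymp\tilde D$ vertices, and $\log\tilde D\ll\log N$. By [JL70, GJ78], its adjacency eigenvalues other than $\pm(q+1)$ have absolute value at most $q^{3/4}+q^{1/4}<q+1$. The argument above, with the heat kernel of the graph, gives $b_w\ll\log N$.

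If $w\mid a\mathfrak n$, use (c). Let $C_1,\dots,C_\nu$ be the components and let $s$ be the number of supersingular points. Let $\tilde Y_0$ be the curve obtained by removing the level at $\mathfrak p$. It is an étale cover, on smooth models, of a fixed curve of level $\ell_1$ or $\ell_2$, and that curve has a supersingular point. Hence
$$\tilde D\ll s\,|\mathrm{SL}_2(\mathcal O_F/\mathfrak p^k)|\le se\nu^2 .$$
Let $\varpi$ be a uniformiser at $\mathfrak p$. The Green function with pole at $C_{j_0}$ takes the value $\phi_i\log|\varpi|_w^{-1}/e$ at $C_i$, where
$$\sum_i\phi_i=0,\qquad\sum_{j\ne i}(C_i\cdot C_j)(\phi_i-\phi_j)=\delta_{ij_0}-1/\nu .$$
Choose $i$ with $\phi_i$ minimal. Since $C_i\cdot C_j\ge s$, we obtain $-s\nu\phi_i\le1/\nu$. Thus we may take $b_w\ll\log|\varpi|_w^{-1}$. The sum of these terms is $O(\log N)$. ∎

### 4.2. Mumford's inequality

Give $\xi$ on $X$ an adelic metric with curvatures $\mu_w$, and let $h_\xi$ be the associated height. The class $\xi$ on $Y$ is $\pi_1^*\xi/D$. The Faltings–Hriljac formula, in the form of [Zha93], gives for $P\ne Q$
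$$\langle P,Q\rangle=-\sum_wg_w(P,Q)+\frac{h_\xi(\pi_1P)+h_\xi(\pi_1Q)-\xi^2}{D}.\tag{4.2}$$

**Proposition 4.2.** *For $P\ne Q$ in $Y(\overline F)$, we have*
$$\langle P,Q\rangle\le c_2\,\frac{h(P)+h(Q)+\log N}{D},\qquad\langle P,P\rangle\ge c_3h(P)-c_2\log N .$$

*Proof.* The first inequality follows from (4.2) and Lemma 4.1.

For the second, let $x=\pi_1P$ lie on a component of genus $g$. By the projection formula,
$$\sum_{\pi_1Q=x}\langle P,Q\rangle=\langle x,x\rangle=2g\,h_\xi(x)+O(1).$$
By (4.2) and Lemma 4.1, each of the $D-1$ terms with $Q\ne P$ is at most $(2h_\xi(x)+O(\log N))/D$. Hence $\langle P,P\rangle\ge(2g-2)h_\xi(x)-O(\log N)$. ∎

## 5. A lower bound for the Néron–Tate pairing

This section proves the following proposition.

**Proposition 5.1.** *There is a constant $c_4\ge1$ with the following property. Let $K\ge2$ be an integer and suppose that $N\ge K^{c_4}$. Then any two distinct non-CM points $P,Q\in Y(\overline F)$ satisfy*
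$$\langle P,Q\rangle\ge-\frac{h(P)+h(Q)}{K}-K^{c_4}(\log N)^2 .$$

Wherever $Q$ is close to $P$, the two points satisfy an analytic relation which does not depend on $\mathfrak n$. We shall use this relation to construct a polynomial which is very small at all such places.

### 5.1. Discs

Cover $X$ by finitely many *charts*. A chart is an affine open subset, embedded in $\mathbb A^3$ over $\overline{\mathbb Q}$, together with an étale function $\lambda$.

There are constants $C_w\ge1$, almost all equal to $1$, such that every $x\in X(\mathbb C_w)$ lies in a chart which is *$w$-good* for $x$. This means the following.

* The function $\lambda-\lambda(x)$ maps a neighbourhood $\Delta(x)$ isomorphically onto the open disc of radius $1/C_w$. The three coordinates are bounded by $C_w$ on $\Delta(x)$.
* Every analytic map from the open unit disc to $X$ which sends $0$ to $x$ sends the open disc of radius $1/C_w$ into $\Delta(x)$.

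For almost all $w$, we take $\Delta(x)$ to be the residue disc. At archimedean places, the second property is the Schwarz–Pick lemma. At finite places, it follows from Schwarz's lemma, because such a map has constant reduction on the stable model [Ber90, §4.5].

A finite étale cover of degree $D$ of a $p$-adic open disc splits once the radius is divided by $(2D)^2$ [DR79]. For $w\nmid a\mathfrak D\mathfrak n$, the map $\pi_1$ splits over all of $\Delta(x)$, by (b) or by simple connectedness. Put $r_w=C_w^{-2}(2D)^{-2}$ if $w\mid a\mathfrak D\mathfrak n$, and $r_w=C_w^{-2}$ otherwise. Put $\rho_w=r_w^{-2}$. Then
$$\sum_w\log\rho_w\ll(\log N)^2 .$$

Let $x_i=\pi_iP$. For each $w$, choose $w$-good charts $\lambda_i$ for $x_i$, and put $t=\lambda_1-\lambda_1(x_1)$. The map $\pi_1$ splits over $|t|_w<r_w$. Let $\Delta_w(P)$ be the sheet containing $P$. On this sheet,
$$\varphi(t)=\lambda_2\circ\pi_2-\lambda_2(x_2)=ut+vt^2+\cdots$$
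is analytic and bounded by $1$. The coefficients $u\ne0$ and $v$ are algebraic numbers which depend only on $P$ and the two charts.

Put $m_w=\log|t(Q)|_w^{-1}$ if $Q\in\Delta_w(P)$, and $m_w=0$ otherwise.

**Lemma 5.2.** $\sum_wg_w(P,Q)\le\sum_wm_w+O((\log N)^2)$.

*Proof.* By (4.1) and Lemma 4.1, we have $g_w(P,\cdot)\le g_w(x_1,\pi_1(\cdot))+b_w$. The Green function of $X$ is a Weil function for the diagonal. Hence
$$g_w(P,Q)\le m_w+\log r_w^{-1}+b_w+O_w(1),$$
except possibly when $Q$ lies on another sheet over $|t|_w<r_w$. On such a sheet, $g_w(P,\cdot)$ is subharmonic. The maximum principle, applied on circles with radius tending to $r_w$, gives the same bound. ∎

There are $O(1)$ pairs of charts. Fix one pair $X_1,X_2$. Let $\mathcal W$ be the set of places at which this pair was chosen and $Q\in\Delta_w(P)$. We must bound $\sum_{w\in\mathcal W}m_w$, so we may assume that $\mathcal W\ne\emptyset$. Put
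$$z=(x_1,x_2,u,v,r,t)\in X_1\times X_2\times\mathbb A^4\subset\mathbb A^{10},$$
where $t=t(Q)\ne0$ and $rt=\lambda_2(\pi_2Q)-\lambda_2(x_2)$. We use the same letters for the coordinate functions.

By Cauchy's estimates, all coordinates of $z$ are bounded by $\rho_w$ for $w\in\mathcal W$. At every other place, the numbers $u',v'$ attached to the $w$-good charts are bounded by $\rho_w$. By the chain rule, $u$ and $v$ are polynomials of degree at most $2$ in $u'$ and $v'$. Their coefficients are values at $(x_1,x_2)$ of rational functions from a fixed finite set. Together with Lemma 3.1(1), this bounds the affine height of $z$:
$$h(z)\ll h(P)+h(Q)+(\log N)^2 .\tag{5.1}$$

### 5.2. The analytic relation

The uniformising projective structure on a component of $X$ is defined over $\overline{\mathbb Q}$. Indeed, it is the only projective structure compatible with all Hecke correspondences, because a quadratic differential on $\mathcal H$ invariant under $B_+^\times$ is zero.

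In the chart $X_i$, the uniformising coordinate is therefore a ratio of solutions of $d^2f/d\lambda_i^2=q_if$, where $q_i\in\overline{\mathbb Q}[X_i]$. Expand the solutions about $x\in X_i$ in the variable $t=\lambda_i-\lambda_i(x)$. Let
$$\alpha_i(x,t)=1+O(t^2),\qquad\beta_i(x,t)=t+O(t^3)$$
be the standard basis. Define
$$\Psi=\beta_2(x_2,rt)\bigl(u\,\alpha_1(x_1,t)-v\,\beta_1(x_1,t)\bigr)-u^2\alpha_2(x_2,rt)\,\beta_1(x_1,t)=\sum_{j\ge0}\Psi_jt^j .$$
Here $\Psi_j$ is a polynomial in $(x_1,x_2,u,v,r)$ of degree $O(j+1)$ and height $O((j+1)^2)$. The function $\Psi$ is holomorphic near $t=0$ on $X_1\times X_2\times\mathbb A^4$. We write $\Psi_{<T}$ for its truncation.

The equation $\Psi=0$ says that $\beta_2/\alpha_2$ is the image of $\beta_1/\alpha_1$ under the Möbius map $s\mapsto u^2s/(u-vs)$. Now $\pi_2\circ\pi_1^{-1}$ is locally a Möbius map in uniformising coordinates, and a Möbius map is determined by its $2$-jet. So the data attached to $P$ satisfy the formal identity
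$$\Psi\bigl(x_1,x_2,u,v,\varphi(s)/s,s\bigr)=0\quad\text{in }\overline{\mathbb Q}[[s]].\tag{5.2}$$

**Lemma 5.3.** *Let $V\subset X_1\times X_2\times\mathbb A^4$ be an irreducible subvariety containing $z$. If $\Psi$ vanishes identically on an analytic branch of $V$ at a point with $t=0$, then $N\ll\deg V$.*

*Proof.* The function $t$ is non-constant on $V$, and $u$ is not identically zero. On the given branch, let $x_i'$ be the points near $x_i$ with
$$\lambda_1(x_1')=\lambda_1(x_1)+t,\qquad\lambda_2(x_2')=\lambda_2(x_2)+rt .$$
They become morphisms to $X$ on a smooth irreducible variety $\tilde V$, which is generically finite of bounded degree over $V$.

On the universal cover of $\tilde V$, lift $x_1,x_2,x_1',x_2'$ to maps $\tau_1,\tau_2,\tau_1',\tau_2'$ into $\mathcal H$, with $\tau_i'$ near $\tau_i$ on the branch. Let $g$ be the Möbius map which sends $\tau_1$ to $\tau_2$ and has the $2$-jet prescribed by $(u,v)$. The hypothesis says that $g\tau_1'=\tau_2'$. At a general point, $\tau_1'\ne\tau_1$, and hence $\tau_2'\ne\tau_2$.

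Let $H$ be the identity component of the Zariski closure of the monodromy group in $\mathrm{PSL}_2(\mathbb C)^4$. Analytic continuation gives
$$\gamma_2\,g\,\gamma_1^{-1}\gamma_1'\,\tau_1'=\gamma_2'\,\tau_2'\qquad\text{for all }(\gamma_1,\gamma_2,\gamma_1',\gamma_2')\in H.\tag{5.3}$$

By [And92, Moo98], the group $H$ is determined by the weakly special closure of the image of $\tilde V$ in $X^4$. Thus the non-constant coordinates fall into classes, and two lifts in the same class differ by a fixed element $b\in B_+^\times$. The group $H$ has one factor $\mathrm{PSL}_2$ for each class. This factor acts on the members of the class through the corresponding conjugations, and trivially on the other coordinates.

In the factor of one class, take the stabiliser of the lift of one member. It fixes all four lifts, so (5.3) becomes $\gamma_2g\gamma_1^{-1}\tau_1'=\tau_2'$. If the class contains $x_1$ but not $x_2$, then the whole stabiliser of $\tau_1$ fixes $\tau_1'$, which is false. The same holds with the indices exchanged. There are therefore two cases.

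* The coordinates $x_1$ and $x_2$ lie in one class, so that $\tau_2=b\tau_1$.
* Both are constant. Then $x_1'$ is non-constant, and (5.3) reads $g\gamma_1'\tau_1'=\gamma_2'\tau_2'$. This forces $x_2'$ into the class of $x_1'$, say $\tau_2'=b\tau_1'$. It then gives $g=b$, so again $\tau_2=b\tau_1$.

The image in $X^2$ of the graph of $b$ is the closure of the image of $\tilde V$ under $(x_1,x_2)$ or $(x_1',x_2')$. Hence it has degree $O(\deg V)$. It contains the non-CM point $(\pi_1P,\pi_2P)$, so it covers a component of the Hecke correspondence of level $\mathfrak n$. Its degree is therefore $\gg N$. ∎

### 5.3. The auxiliary polynomial

The *size* of a polynomial over $\overline{\mathbb Q}$ is the maximum of its degree and the logarithmic affine height of its coefficients. We use three standard facts, in a fixed number of variables and with $L\ge2$.

* **(E1)** For ideals generated in degree at most $L$, Gröbner bases, colon ideals and minimal primes have generators of degree $L^{O(1)}$. A member of degree at most $L$ has a representation with cofactors of degree $L^{O(1)}$ [Her26, Dub90].
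* **(E2)** If the generators have size at most $L$, then each minimal prime has generators of size $L^{O(1)}$. Indeed, its Chow form has height $L^{O(1)}$ by the arithmetic Bézout theorem [BGS94], and its members of given degree solve a linear system read off from the Chow form.
* **(E3)** Fix a system of equations expressing the partial derivatives of holomorphic germs $f_1,\dots,f_m$ on $\mathbb C^n$ as polynomials in the coordinates and the $f_i$. An isolated common zero of $n$ polynomials of degree at most $L$ in the coordinates and the $f_i$ has multiplicity $L^{O(1)}$ [GK98].

**Lemma 5.4.** *Let $V\ni z$ be an irreducible subvariety of $X_1\times X_2\times\mathbb A^4$ whose ideal $I$ is generated by polynomials of size at most $L$. Suppose that $\Psi$ vanishes identically on no branch of $V$ along $t=0$. Then there are integers $e\ge0$ and $M\ge1$, and polynomials $p,f_1,f_2$, such that*
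$$p\notin I,\qquad\deg p\le M,\qquad t^ep\equiv f_1\Psi_{<T}+f_2t^T\pmod I,\qquad T=e+KM .$$
*The integers and the sizes of the polynomials are at most $(KL)^{O(1)}$.*

*Proof.* Let $k=\dim V$.

*Choice of $e$.* Let $Z$ be a component of $V\cap\{t=0\}$, and let $\zeta$ be a general point of $Z$. Near $\zeta$, the zero set of $\Psi$ on $V$ is $Z$. Choose $k-1$ affine linear forms $l_j$ which cut $Z$ transversally at $\zeta$. Then $\Psi$ and five general linear combinations of the $l_j$ and the generators of $I$ have an isolated common zero at $\zeta$ on the six-dimensional manifold $X_1\times X_2\times\mathbb A^4$.

We apply (E3) in the local coordinates $(\lambda_1,\lambda_2,u,v,r,t)$. The germs are the affine coordinates of $x_i$ and $x_i'$, together with the values and first derivatives of a basis of solutions at these points. The multiplicity is at most an integer $e=L^{O(1)}$, independent of $Z$.

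Put $\mathfrak a=I+(\Psi_{<e+1},t^{e+1})$. The ideal $\mathfrak a+(l_1,\dots,l_{k-1})$ has colength at most $e$ at $\zeta$. Hence $\mathfrak a$ has colength at most $e$ at the generic point of $Z$, and so contains $t^e$ there. The ideal $\mathfrak b=(\mathfrak a:t^e)$ contains $I$ and $t$. It follows that its zero set has dimension at most $k-2$, and is empty if $k\le1$.

*Counting conditions.* Take a Gröbner basis of $\mathfrak b$ for a graded order, of degree at most $L'=L^{O(1)}$. A standard monomial has at most $k-2$ exponents which are at least $L'$. So there are at most $L^{O(1)}j^{k-2}$ standard monomials of degree at most $j$, for $j\ge1$, and none if $k\le1$.

Put $\mathfrak c=I+(\Psi_{<T},t^T)$. Modulo $\mathfrak c$, we have $\Psi_{<e+1}\equiv-\sum_{e<j<T}\Psi_jt^j$. By (E1), each member $b$ of the Gröbner basis therefore satisfies
$$t^eb\equiv\sum_{j\ge1}t^{e+j}b_j\pmod{\mathfrak c},\qquad\deg b_j\le L''j,\qquad L''=L^{O(1)} .$$
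Let $\deg p\le M$. Divide by the Gröbner basis, apply this congruence, and repeat with the successive powers of $t$. We obtain
$$t^ep\equiv\sum_{0\le j<KM}t^{e+j}p_j\pmod{\mathfrak c},$$
where $p_j$ is a combination of standard monomials of degree at most $M+L''j$.

Thus the classes of the polynomials $t^ep$ modulo $\mathfrak c$ span a space of dimension at most $(KL)^{O(1)}M^{k-1}$, which is zero if $k\le1$. The classes of the polynomials $p$ modulo $I$ span a space of dimension at least $M^k/k!$. For a suitable $M=(KL)^{O(1)}$, there is therefore some $p\notin I$ with $t^ep\in\mathfrak c$.

*Heights.* By (E1), this membership holds with cofactors of degree $(KL)^{O(1)}$. It is a homogeneous linear system for $p$ and the cofactors, whose dimensions and height are $(KL)^{O(1)}$. By Cramer's rule, its solution space has a basis of height $(KL)^{O(1)}$. Some member of this basis has $p\notin I$. ∎

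### 5.4. Proof of Proposition 5.1

Begin with the component $V$ of $X_1\times X_2\times\mathbb A^4$ containing $z$, and apply Lemma 5.4. If $p(z)=0$, replace $V$ by a component of $V\cap\{p=0\}$ containing $z$, and repeat.

The dimension drops at each step. So, by (E2), all sizes and degrees which occur are $K^{O(1)}$. If $c_4$ is large enough, Lemma 5.3 supplies the hypothesis of Lemma 5.4 each time. We reach a polynomial with $p(z)\ne0$, at the latest when $V=\{z\}$.

Let $w\in\mathcal W$. By (5.2), the function $\Psi_{<T}(x_1,x_2,u,v,\varphi(s)/s,s)$ vanishes to order $T$ at $s=0$. Its arguments are bounded by $\rho_w$ on $|s|_w<r_w$. Schwarz's lemma and the congruence in Lemma 5.4 give the first of the following bounds, and the second is trivial:
$$|p(z)|_w\le\Theta_w|t|_w^{KM}\quad(w\in\mathcal W),\qquad|p(z)|_w\le\Theta_w\max(1,\|z\|_w)^M\quad(\text{all }w).$$
Here $\Theta_w\ge1$ is a product of a power of $\rho_w$ and local norms of $p,f_1,f_2,\Psi_{<T}$, so that $\sum_w\log\Theta_w\le K^{O(1)}(\log N)^2$.

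The product formula now gives
$$\sum_{w\in\mathcal W}m_w\le\frac{h(z)}K+K^{O(1)}(\log N)^2 .$$
Sum over the pairs of charts, and apply (5.1), Lemma 5.2 and (4.2). Replacing $K$ by a constant multiple completes the proof. ∎

## 6. An identity on the Mordell–Weil group

For a positive integer $m$, define a correspondence on $Y$ by
$$T_m[z,g]=\sum_b[z,gb],\qquad b\in(R\cap\hat B^\times)/U_\mathfrak n,\quad|\mathrm{Nrd}\,b|^{-1}=m .$$
No coprimality condition is imposed on $m$. These correspondences are étale, so they send $[P]$ to the sum of the classes $[Q]$ for $Q$ in $T_mP$.

Let $n=[F:\mathbb Q]$, and put
$$\gamma(s)=\bigl((2\pi)^{-s}\Gamma(1+s)\bigr)^n,\qquad\omega(y)=\frac1{2\pi i}\int_{\mathrm{Re}\,s=2}\gamma(s)\,y^{-s}\,\frac{ds}s .$$
Then $\omega(y)$ is the probability that a product of $n$ independent standard exponential variables exceeds $(2\pi)^ny$. In particular, $\omega$ is positive, decays rapidly, and tends to $1$ as $y\to0$.

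**Lemma 6.1.** *For $A\ge1$, uniformly in $\mathfrak n$,*
$$\sum_m\frac{\deg T_m}m\,\omega(m/A)\,(1+\log m)\ll A(\log2A)^{c_5}.$$

*Proof.* Let $\mathfrak p\mid\mathfrak n$ have norm $q$. On $R_\mathfrak p$, the reduced norm has the form $y_1y_2-\varpi^ky_3y_4$. Conditioning on the valuation of $y_1$ shows that it is divisible by $\varpi^j$ with probability at most $(j+1)q^{-j}$. A coset $bR_\mathfrak p^\times$ whose norm has valuation $j$ has measure $q^{-2j}(1-1/q)^2$. So there are at most $4(j+1)q^j$ such cosets.

The same bound holds at the other primes. Hence $\deg T_m\ll m\,\tau(m)^{O(1)}$, where $\tau$ is the divisor function, and the lemma follows. ∎

**Proposition 6.2.** *For every $Z\in J(F)\otimes\mathbb R$ and every $A>0$,*
$$\sum_m\frac{\omega(m/A)}m\,T_mZ=\sum_m\frac{\omega(mA/N')}m\,WT_mZ .$$

*Proof.* The Hecke module $J(F)\otimes\mathbb C$ is a sum of modules $\pi^{U_\mathfrak n}$. Each $\pi$ corresponds to a Hilbert newform of parallel weight $2$ with trivial central character. If $n$ is even, then $\mathfrak D\ne(1)$, and each prime dividing $\mathfrak D$ divides the level of this newform exactly once.

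We use Zhang's extension of the theorem of Kolyvagin and Logachev [Zha01, Theorem A]. It applies to such a newform when $n$ is odd or some prime divides the level exactly once. It asserts that, if the central $L$-value is non-zero, then the associated abelian variety has finitely many $F$-points. Therefore $L(\tfrac12,\pi)=0$ for every $\pi$ which occurs.

On $\pi^{U_\mathfrak n}$, the series $\mathcal D(s)=\sum_mT_m\,m^{-1-s}$ is the finite part of the zeta integral of the characteristic function of $R$. By [JL70, §§13–14], it is $L(\tfrac12+s,\pi)$ times a matrix of finite Dirichlet sums. In particular, it is entire and $\mathcal D(0)=0$.

The Fourier transform of the characteristic function of $R$ is $1/N'$ times that of $\eta^{-1}R$. This lattice is stable under the main involution, and $\pi(\bar b)=\pi(b)^{-1}$. Multiply the local functional equations of [JL70, §§13–14] and compare with the functional equation of $L(s,\pi)$. The finite $\varepsilon$-factors cancel. There remains a sign $-1$ for each prime dividing $\mathfrak D$, and an $\varepsilon$-factor $-1$ for each real place.

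The algebra $B$ ramifies at an even number of places, of which $n-1$ are real. So the total sign is $-1$:
$$\gamma(-s)\,\mathcal D(-s)=-N'^{\,s}\,\gamma(s)\,W\mathcal D(s).\tag{6.1}$$

The operator on the left of the proposition is
$$\frac1{2\pi i}\int_{\mathrm{Re}\,s=2}\gamma(s)\,\mathcal D(s)\,A^s\,\frac{ds}s .$$
Move the contour to $\mathrm{Re}\,s=-2$. There is no residue, since $\gamma\mathcal D$ is entire and vanishes at $0$. Substituting $-s$ for $s$ and using (6.1) gives the operator on the right. ∎

## 7. Isogeny estimates and Galois orbits

### 7.1. The main estimate

**Proposition 7.1.** *Let $x,y,d$ be as in Theorem 1.1. Suppose that $\mathfrak n=\mathfrak n(x,y)$ is prime to $a$, and let $N$ be its norm. Then there is $\sigma\in\mathrm{Gal}(\overline F/F)$, preserving the orbit, with*
$$\delta(\sigma x,y)\le(2d\log3N)^{c_6}.$$

*Proof.* Let $A=\lceil(2d\log3N)^c\rceil$, where $c$ is a large constant, and let $K=A^2$. If $N<K^{c_4}$, then $\sigma=1$ suffices. So assume that $N\ge K^{c_4}$.

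Lift $(x,y)$ to $P\in Y(\overline F)$. Let $P_1,\dots,P_{d'}$ be its conjugates over $F$, so that $d'\ll d$.

Suppose that $P_i$ occurs in $WT_mP_j$ for some $m\le A$. Then $WP_i$ occurs in $T_mP_j$. Applying $\pi_1$, we find a conjugate of $x$ and a conjugate of $y$ in one orbit with $\delta\le m$. This proves the proposition. So assume that there is no such coincidence.

Let $Z=\sum_i[P_i]$. Pair both sides of Proposition 6.2 with $Z$, and call the results $S_1$ and $S_2$. Each is a combination, with positive coefficients, of pairings $\langle P_i,Q\rangle$. Here $Q$ occurs in $T_mP_j$ for $S_1$, and in $WT_mP_j$ for $S_2$. Put $H=h(P)+\log N$. By Lemma 3.1(1), every such $Q$ satisfies $h(Q)\ll H(1+\log m)$.

In $S_1$, the terms with $Q=P_i$ are non-negative, and one of them has $m=1$. Apply Proposition 5.1 and Lemma 6.1 to the other terms. This gives
$$S_1\ge\tfrac12\langle P,P\rangle-O\bigl(d^2A(\log N)^{c_5}\bigr)\Bigl(\frac HK+K^{c_4}(\log N)^2\Bigr).$$

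In $S_2$, first consider the terms with $Q=P_i$, for fixed $i$ and $j$. Since $P_j$ is non-CM, the elements $b$ which contribute form at most one class modulo $\hat F^\times U_\mathfrak n$. Their norms are $m_0\mathrm{Nm}(\mathfrak r)^2$, where $\mathfrak r$ runs over the integral ideals of $F$, and there are $O(1)$ cosets for each $\mathfrak r$. By assumption, $m_0>A$. So these terms contribute $O(d^2\langle P,P\rangle/A)$ in total.

Apply Proposition 4.2 and Lemma 6.1 to the other terms. Since $N'\ll D$, we obtain
$$S_2\le O\Bigl(\frac{d^2}A\Bigr)\langle P,P\rangle+O\Bigl(\frac{d^2(\log N)^{c_5}}A\Bigr)H .$$

Now $S_1=S_2$, and $\langle P,P\rangle\ge c_3h(P)-c_2\log N$. If $c$ is large enough, it follows that $h(P)\le A^{O(1)}$. Lemma 3.1(2) then gives $N\le A^{O(1)}$, so $\sigma=1$ suffices. ∎

### 7.2. Proof of Theorem 1.1

Fix a second auxiliary integer $a'$, as in section 3.3 and prime to $a$. We shall repeatedly use the fact that $N\le(2d\log3N)^{c_6}$ implies $N\le(2d)^{O(1)}$.

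Let $\mathcal G$ be the stabiliser of the Hecke orbit in $\mathrm{Gal}(\overline F/F)$. In each tree $\mathcal T_\mathfrak p$, let $o_\mathfrak p$ be the circumcentre of the finite set $\mathcal Gx_\mathfrak p$. It is a vertex or the midpoint of an edge. It is fixed by $\mathcal G$, and equals $x_\mathfrak p$ for almost all $\mathfrak p$.

Call a point of the orbit *central* if each coordinate is within distance $\frac12$ of $o_\mathfrak p$. The central points form a cube, on which $\mathcal G$ acts by translations. Each point of the orbit has a unique nearest central point, obtained coordinate by coordinate. Let $x'$ and $y'$ be those nearest to $x$ and $y$. An element of $\mathcal G$ which fixes $x$ also fixes $x'$, and hence the whole cube. So all central points are defined over $F(x)$.

*Distance to the cube.* Let $x''$ agree with $x'$ at the primes dividing $a$, and with $x$ elsewhere. It is defined over $F(x)$. Since $\mathcal G$ preserves central coordinates, every $\sigma\in\mathcal G$ satisfies
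$$\delta(\sigma x'',x)\ge\delta(x'',x),\qquad\delta(\sigma x',x'')\ge\delta(x',x'').$$
Apply Proposition 7.1 to $(x'',x)$ using $a'$, and to $(x',x'')$ using $a$. We obtain $\delta(x',x)\le(2d)^{O(1)}$. Likewise $\delta(y',y)\le(2d)^{O(1)}$.

*Distance within the cube.* Choose $\sigma\in\mathcal G$ to minimise the norm $N$ of the prime-to-$a$ part of $\mathfrak n(\sigma x',y')$. Let $y''$ be the central point which agrees with $\sigma x'$ at the primes dividing $a$, and with $y'$ elsewhere. Apply Proposition 7.1 to $(\sigma x',y'')$. By minimality, $N\le(2d\log3N)^{c_6}$.

The ideal $\mathfrak n(\sigma x',y')$ is squarefree, so its $a$-part is bounded. Therefore $\delta(\sigma x',y')\le(2d)^{O(1)}$. Since $\sigma$ acts on the cube as an isometry of order at most $2$, we also have $\delta(\sigma y',x')=\delta(y',\sigma x')$. The triangle inequality completes the proof. ∎

### 7.3. Proof of Corollary 1.2

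Fix a point $x$ of degree at most $d$ in the orbit. By Theorem 1.1, every other such point $y$ satisfies $\delta(\sigma x,y)\le(2d^2)^\kappa$ for one of the at most $d$ conjugates $\sigma x$. The number of points within $\delta\le L$ of a given point is $O(L^3)$. This proves (1).

In the notation of section 7.2, $\mathfrak n(x,y)$ divides $\mathfrak n(x,x')\,\mathfrak n(x',y')\,\mathfrak n(y',y)$. The outer factors have norm $(2d)^{O(1)}$. The middle factor is squarefree. If it has $j$ prime factors, then the cube has at least $2^j$ vertices, all of degree at most $d$. So (2) follows from (1). ∎

### 7.4. Proof of Theorem 1.3

In this proof, implied constants may also depend on $C$. Let $d=[F(x,y):F]$, and take $\sigma$ from Theorem 1.1. Let $C'$ be the transpose of $\sigma C$. There are finitely many possibilities for $C'$.

Consider the set of $(s_1,s_2,s_1',s_2')\in X(1)^4$ such that $(s_1,s_2)\in C$ and the pairs $(s_1,s_1')$ and $(s_2,s_2')$ lie on the Hecke correspondences of levels $\mathfrak n(x,\sigma y)$ and $\mathfrak n(y,\sigma x)$. Let $\tilde C$ be an irreducible component containing $(x,y,\sigma y,\sigma x)$. It is a curve of degree $(2d)^{O(1)}$ which surjects onto $C$.

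The curve $C$ has infinitely many points of height $O(1)$. By Lemma 3.1(1), $\tilde C$ therefore has infinitely many points of height $O(\log2d)$. Zhang's inequality [Zha95] bounds the height of a curve by its degree times a constant multiple of its essential minimum, up to $O(\deg)$. Hence $\tilde C$ has height $(2d)^{O(1)}$.

Since $C$ is not reversible, $\tilde C$ is not contained in $X(1)^2\times C'$. Their intersection is thus finite, and it contains $(x,y,\sigma y,\sigma x)$. The arithmetic Bézout theorem [BGS94] gives $h(x)\le(2d)^{O(1)}$. The theorem now follows from Lemma 3.1(2). ∎
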